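\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{construction}[thm]{Construction}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\dd}{\mathrm{dd}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Frac}{\mathrm{Frac}}

\begin{document}

\title{On a $C_{3/2}$ field which is not $C_1$}
\author{Claude}
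\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a real number $r$, a field is called $C_r$ if every form of degree $d$ in
more than $d^r$ variables over it has a non-trivial zero. We construct a
Henselian field of characteristic $0$ which is $C_{3/2}$ and carries an
anisotropic sextic form in nine variables. Its Diophantine dimension is
therefore not an integer. The proof rests on two Tsen--Lang theorems for
ramified extensions of a Laurent series field. One is derived from the converse
to the Graber--Harris--Starr theorem, and the other from an Euler class
computation in Morava $K$-theory of height two.
\end{abstract}

\tableofcontents

\section*{Introduction}

A form in sufficiently many variables, compared with its degree, tends to have a
non-trivial zero. Lang (\cite{Lang}) measured this tendency by the property
$C_r$: a field $K$ is $C_r$ if every form of degree $d$ in $n>d^r$ variables
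over $K$ has a non-trivial zero. The definition makes sense for any real
$r\ge0$, and
\[
\dd(K):=\inf\{r\in\mathbb{R}_{\ge0};\ K\text{ is }C_r\}
\]
is the Diophantine dimension of $K$. It equals $0$ for algebraically closed
fields and $1$ for finite fields. By theorems of Tsen, Lang, Nagata and
Greenberg (\cite{Lang}, \cite{Nag}, \cite{Gre}), it increases by one on passing
from $K$ to $K(t)$ or $K((t))$. It is infinite for $\Q_p$ (\cite{AK}). In all of
these examples, a finite Diophantine dimension is an integer. Whether a $C_r$
field must be $C_{\lfloor r\rfloor}$ is a basic question on the definition (see
\cite[\S~1.2]{Poo}).

Two methods are available for building fields with unusual Diophantine
behavior. Ax (\cite{Ax}) used Puiseux series with restricted denominators to
obtain a field of cohomological dimension one and infinite Diophantine
dimension. Merkurjev (\cite{Mer}) and Colliot-Th\'el\`ene--Madore (\cite{CTM})
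used infinite towers of function fields, along which a chosen variety acquires
no point. Both methods readily produce anisotropic forms. The difficulty is to
bound $\dd$ from above by a number which is not an integer, since counting
coefficients of polynomials, as Tsen and Lang do, costs a full factor $d$ for
each variable. For divisible value groups, Gambardella and Kartas (\cite{GK})
recently removed this factor under hypotheses on the residue field. Here we
remove only a part of it, which depends on the prime factorization of $d$.

For a prime $\ell$, let $d_\ell$ denote the largest power of $\ell$ dividing
$d$.

\begin{thm}[Theorem~\ref{thm:main}]\label{thm:intro}
There exists a countable Henselian valued field $K$ of characteristic $0$ with
the following properties.
\begin{enumerate}
\item[(i)] Every form of degree $d$ in more than $d\cdot\min(d_2,d_3)$ variables
over $K$ has a non-trivial zero.
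\item[(ii)] Some form of degree $6$ in $9$ variables over $K$ has no non-trivial
zero.
\end{enumerate}
In particular, $1<\log_69\le\dd(K)\le3/2$.
\end{thm}

It follows that every interval $(m,m+\frac12]$ with $m\in\Z_{\ge1}$ contains a
Diophantine dimension (Corollary~\ref{cor:higher}). We do not determine the
exact value of $\dd(K)$, nor the set of all Diophantine dimensions.

Let us outline the proof. Let $P$ be the degree one Picard variety of the
generic curve of genus two. By a tower of function fields, we construct a field
$k$ over which $P$ has no point, and over which every variety has a point unless
that would force a point of $P$. Some plane sextic maps to $P$, so there is an
anisotropic ternary sextic over $k$. As in Ax's example, it yields a sextic in
nine variables which is anisotropic over every totally ramified extension of
$k((t))$ of degree prime to $3$. The field $K$ is a union of extensions of this
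kind, and we have to supply zeros in two ranges.

For $n>d\,d_3$, we use the absence of rational curves on $P$. A theorem of
Graber, Harris, Mazur and Starr (\cite{GHMS}) provides a rationally connected
variety in a component of the special fiber of multiplicity prime to $3$.

For $n>d\,d_2$, we use $\dim P=2$, which makes $P$ invisible to Morava
$K$-theory of height two. This is an instance of the degree formula of Rost and
Levine--Morel (\cite{LM}). Applied directly to Lang's system of equations, it
gives only the range $n>d\,d_2^2$. We therefore substitute $t=ws^N$, where $N$
is a large power of $2$ and $w$ is a further unknown, and take into account the
action of $\mathbb{G}_m$ rescaling $s$. The Euler class of the new system is
governed by the quotient of a formal group of height two by a cyclic subgroup of
order $N$. The Hasse invariant of this quotient is nilpotent of order at least
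$3N/2$. Hence, for large $N$, the quotient behaves like a formal group of height
one, and a factor $d_2$ is saved.

\section*{Structure of the paper}
In \S~\ref{sec:pre}, we state the results quoted from the literature and prove
two lemmas on forms over Laurent series fields. In \S~\ref{sec:res}, we
construct the residue field $k$. In \S~\ref{sec:three} and \S~\ref{sec:two}, we
treat the ranges $n>d\,d_3$ and $n>d\,d_2$ respectively. In \S~\ref{sec:main},
we construct $K$.

\section*{Convention}
All ground fields have characteristic $0$, and we fix an embedding
$\Qbar\subset\C$. A form is a homogeneous polynomial of positive degree. It is
isotropic over a field if it has a non-trivial zero there, and anisotropic
otherwise. A vector over a valued field is primitive if its coordinates are
integral and one of them is a unit. A rationally connected variety is a
geometrically integral variety in which two general geometric points lie on an
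irreducible rational curve.

\section{Preliminaries}\label{sec:pre}

\subsection{Forms over Laurent series fields}

\begin{dfn}
Let $F$ be a Henselian discrete valuation field. A finite extension $L/F$ is
\emph{allowed} if it is totally ramified of degree prime to $3$.
\end{dfn}

The next lemma is a uniform variant of Greenberg's theorem. The proof is the
usual ultraproduct argument.

\begin{lem}\label{lem:depth}
Let $k$ be a field and $f$ a form over $k[[t]]$ which is anisotropic over every
allowed extension of $k((t))$. Then there exists $c\in\Z_{>0}$ such that
$f(x)\notin t^c\oo_L$ for every allowed extension $L$ and every primitive vector
$x$ over $L$.
\end{lem}
\begin{proof}
Otherwise, choose for each $c$ an allowed extension $L_c$ and a primitive vector
$x_c$ with $f(x_c)\in t^c\oo_{L_c}$. Let $\oo^*$ be a non-principal ultraproduct
of the rings $\oo_{L_c}$, and let $x$ be the vector defined by $(x_c)$. Then
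$\oo^*$ is a Henselian valuation ring, $\mathfrak{p}:=\bigcap_jt^j\oo^*$ is a
prime ideal, and $f(x)\in\mathfrak{p}$. The localization $\oo^*_{\mathfrak{p}}$
is a Henselian valuation ring containing the field $k((t))$ of characteristic
$0$. Hence its residue map has a section which is a homomorphism of
$k((t))$-algebras. Reducing $x$ and applying this section, we obtain a
non-trivial zero of $f$ in $\Frac(\oo^*)$. By \L o\'s's theorem, $f$ is
isotropic over some $L_c$, a contradiction.
\end{proof}

\begin{thm}[Esnault--Levine--Wittenberg, \cite{ELW}]\label{thm:ELW}
Let $Z$ be a proper scheme over $\C((t))$ and $\mathcal{F}$ a coherent sheaf on
$Z$. The greatest common divisor of the degrees of the closed points of $Z$
divides $\chi(Z,\mathcal{F})$.
\end{thm}

\begin{lem}\label{lem:prime3}
Any $\rho$ forms of degree $d$ in $\nu>\rho d_3$ variables over $\C((t))$ have a
non-trivial common zero over $\C((t^{1/e}))$ for some $e$ prime to $3$.
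\end{lem}
\begin{proof}
Let $Z\subset\PP^{\nu-1}$ be their zero scheme. Put $y:=1-[\oo(-1)]$, so that
$K_0(\PP^{\nu-1})=\Z[y]/(y^\nu)$. By the Koszul complex, the class
\[
(1-(1-y)^d)^\rho\,y^{\nu-1-\rho d_3}
\]
is an integral combination of classes of coherent sheaves on $Z$. Modulo $3$,
the polynomial $1-(1-y)^d$ has order $d_3$ in $y$. So the above class is
congruent to $\pm y^{\nu-1}$, and its Euler characteristic is prime to $3$. By
Theorem~\ref{thm:ELW}, $Z$ has a closed point of degree $e$ prime to $3$. Its
residue field is $\C((t^{1/e}))$.
\end{proof}

\subsection{Sections over curves}

We use the main theorem of \cite{GHMS} in the following form.

\begin{thm}[Graber--Harris--Mazur--Starr]\label{thm:GHMS}
Let $B$ be an irreducible complex variety of positive dimension and $Z\to B$ a
proper morphism. Assume that, for every morphism from a smooth irreducible curve
$\Gamma$ to $B$, the scheme $Z\times_B\Gamma$ has a $\C(\Gamma)$-point. Then the
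generic fiber of $Z\to B$ contains a rationally connected $\C(B)$-subvariety.
\end{thm}

\subsection{Morava $K$-theory of height two}\label{subsec:morava}

Let $k$ be a field and $\Omega$ the algebraic cobordism of quasi-projective
$k$-schemes. We use the following results of \cite{LM}.
\begin{enumerate}
\item[(a)] The group $\Omega(Z)$ is generated by classes $[V\to Z]$ of
projective morphisms with $V$ smooth and integral. On smooth varieties, $\Omega$
is an oriented cohomology theory. In particular, it has Chern classes, and it
satisfies homotopy invariance and the projective bundle formula. Its coefficient
ring is the Lazard ring $\LL=\bigoplus_{i\ge0}\LL_i$, graded by dimension.
\item[(b)] For a closed subscheme $Z\subset X$, the sequence
$\Omega(Z)\to\Omega(X)\to\Omega(X\setminus Z)\to0$ is exact.
\item[(c)] (Generalized degree formula, \cite[\S~4.4]{LM}.) The $\LL$-module
$\Omega(Z)$ is generated by the classes of resolutions of the integral closed
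subschemes of $Z$.
\end{enumerate}

\begin{notation}
Let $\cG$ be Honda's formal group law over $\Z_2$, with logarithm
$\sum_{i\ge0}x^{4^i}/2^i$ (\cite{Haz}). We write $x+_{\cG}y$ for its addition
and $[j]$ for multiplication by $j$. We have $[2](x)\equiv x^4\pmod 2$. Let
$\varphi:\LL\to\F_2$ classify the reduction of $\cG$. All monomials of $\cG$
have degree congruent to $1$ modulo $3$, hence
\begin{equation}\label{eq:phi}
\varphi(2)=0,\qquad\varphi(\LL_1)=\varphi(\LL_2)=0.
\end{equation}
Put $A(X):=\Omega(X)\otimes_{\LL,\varphi}\F_2$. For $X$ projective, let
$\int_X:A(X)\to\F_2$ be the push-forward to $\Spec(k)$.
\end{notation}

\begin{lem}\label{lem:duality}
If $Q$ is an iterated projective bundle over $\Spec(k)$, then the pairing
$(\alpha,\beta)\mapsto\int_Q\alpha\beta$ on $A(Q)$ is perfect.
\end{lem}
\begin{proof}
Let $\pi:Q\to Q'$ be the last bundle, with fiber $\PP^m$, and put
$h:=c_1(\oo(1))$. The ring $A(Q')$ is local Artinian, and $A(Q)$ is free over it
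with basis $1,h,\dots,h^m$. Modulo the maximal ideal, the matrix
$(\pi_*h^{i+j})$ becomes the corresponding matrix for $\PP^m$. Its entries are
$1$ for $i+j=m$ and $0$ for $i+j>m$. So $(\pi_*h^{i+j})$ is invertible, and the
assertion follows by induction.
\end{proof}

\section{The residue field}\label{sec:res}

\subsection{A torsor under an abelian surface}

\begin{notation}
Let $k_0:=\Qbar(a_0,\dots,a_6)$ be a rational function field, and put
$\sigma(x,z):=\sum_ia_ix^iz^{6-i}$. Let $Y\subset\PP(1,1,3)$ be the genus two
curve $y^2=\sigma(x,z)$ over $k_0$. Put $P:=\Pic^1_{Y/k_0}$. This is a torsor
under the Jacobian $J$ of $Y$, and $Y$ embeds in $P$.
\end{notation}

\begin{lem}\label{lem:generic}
We have $P(k_0)=\emptyset$.
\end{lem}
\begin{proof}
Let $S$ be the complement of the vertex in $\PP(1,1,3)$. It is the total space
of $\oo(3)$ over $\PP^1$. The universal curve $\mathcal{Y}\subset\A^7\times S$
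is an affine space bundle over $S$. Hence $\mathcal{Y}$ is smooth and
$\Pic(\mathcal{Y})$ is generated by the pull-back of $\oo_{\PP^1}(1)$. It
follows that every line bundle on $Y$ has even degree. In view of the exact
sequence
\[
\Pic(Y)\to\Pic_{Y/k_0}(k_0)\to\Br(k_0)\to\Br(Y),
\]
it suffices to show that the last map is injective.

Let $\beta$ be in its kernel. The squares form a closed subset of dimension $4$
in the space $\A^7$ of binary sextics. So the fiber of $\mathcal{Y}$ over any
point $\xi\in\A^7$ of codimension one is geometrically integral. Therefore the
valuation at $\xi$ extends to $k_0(Y)$ with ramification index one, and
$\kappa(\xi)$ is algebraically closed in the new residue field. This forces the
residue of $\beta$ at $\xi$ to vanish. Thus $\beta\in\Br(\A^7_{\Qbar})=0$.
\end{proof}

\begin{dfn}
An extension field $E$ of $k_0$ is \emph{admissible} if $P(E)=\emptyset$.
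\end{dfn}

\begin{lem}\label{lem:adm}
Let $E$ be admissible.
\begin{enumerate}
\item[(i)] Every closed point of $P_E$ has even degree.
\item[(ii)] The fields $E((\varepsilon))$ and $\Frac(E\otimes_{\Qbar}\C)$ are
admissible.
\item[(iii)] If $W$ is a rationally connected $E$-variety, then $E(W)$ is
admissible.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The class of $P$ in $H^1(E,J)$ is non-zero. It is killed by $2$, because
$\Pic^2_{Y/k_0}$ contains the canonical class. It is also killed by the degree
of any closed point of $P_E$.

(ii) The first field is admissible since $P$ is proper. A point of $P$ over the
second field is defined on a dense open subset of $T_E$ for some
$\Qbar$-variety $T$. Since $T(\Qbar)$ is dense in $T_E$, it would specialize to
an $E$-point.

(iii) A rational map from $W$ to $P_E$ is geometrically constant, since abelian
varieties contain no rational curves. Its image would be an $E$-point.
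\end{proof}

\subsection{Construction of $k$}

\begin{construction}\label{const:k}
We define countable admissible fields $k_0\subset k_1\subset\cdots$ as follows.
Given $k_i$, list the countably many $k_i$-schemes of finite type up to
isomorphism. Run through the list, starting from $k_i$. Whenever a scheme has a
point in an admissible extension of the current field, adjoin the coordinates of
one such point. Let $k_{i+1}$ be the resulting union, and put
$k:=\bigcup_ik_i$. Then $k$ is countable and admissible, and it has the
following property.
\begin{itemize}
\item[$(*)$] A $k$-scheme of finite type which has a point in an admissible
extension of $k$ has a $k$-point.
\end{itemize}
\end{construction}

From now on, $k$ denotes this field.

\begin{lem}\label{lem:sextic}
The form $f_0(x,z,w):=w^6-\sigma(x,z)$ is anisotropic over $k$.
\end{lem}
\begin{proof}
A non-trivial zero gives the point $(x:z:w^3)$ of $Y(k)\subset P(k)$.
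\end{proof}

\begin{prop}\label{prop:euler}
Let $Q$ be an iterated projective bundle over $\Spec(k)$, and
$Q^\circ\subset Q$ an open subset. Let $\mathcal{E}$ be a vector bundle on
$Q^\circ$ whose top Chern class in $A(Q^\circ)$ is non-zero. Then every section
of $\mathcal{E}$ vanishes at some $k$-point.
\end{prop}
\begin{proof}
First, $\int_{P_k}=0$. Indeed, by \S~\ref{subsec:morava}~(c) and
Lemma~\ref{lem:adm}~(i), the image of $\Omega(P_k)$ in $\LL$ lies in the ideal
generated by $2$, $\LL_1$ and $\LL_2$. This ideal is killed by $\varphi$ by
(\ref{eq:phi}).

Suppose that the zero scheme $Z$ of a section has no $k$-point. The top Chern
class vanishes on $Q^\circ\setminus Z$. By \S~\ref{subsec:morava}~(a) and (b),
it is a sum of classes $[V\to Q^\circ]$, where $V$ is smooth, integral and
projective over $Z$. It suffices to show that each of these classes is zero.

By resolution of singularities, $V\to Q^\circ$ is the restriction over $Q^\circ$
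of a morphism $\iota:\overline{V}\to Q$ with $\overline{V}$ smooth, integral and
projective. Since $Z$ has a $k(V)$-point, $k(V)$ is not admissible by $(*)$. So
there is a rational map from $\overline{V}$ to $P_k$. It is a morphism, because
$\overline{V}$ is smooth and $P_k$ is a torsor under an abelian variety. Thus
$\int_{\overline{V}}$ factors through $\int_{P_k}=0$, and
\[
\int_Q[\overline{V}\to Q]\cdot\beta=\int_{\overline{V}}\iota^*\beta=0
\quad\text{for all }\beta\in A(Q).
\]
By Lemma~\ref{lem:duality}, $[\overline{V}\to Q]=0$. Restricting to $Q^\circ$,
we obtain $[V\to Q^\circ]=0$.
\end{proof}

\section{Forms in more than $d\,d_3$ variables}\label{sec:three}

\subsection{Function fields of complex curves}

\begin{lem}\label{lem:curve}
Let $E$ be the function field of a complex curve, and $f$ a form of degree $d$
in $n>d\,d_3$ variables over $E[t]$. Then $f$ is isotropic over $E((t^{1/e}))$
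for some $e$ prime to $3$.
\end{lem}
\begin{proof}
Let $H$ be an effective divisor of degree $\delta>0$ on the smooth projective
model of $E$, such that the coefficients of $f$ lie in
$H^0(\oo(H))\otimes_\C\C[t]$. We look for a zero in
$H^0(\oo(mH))^n\otimes_\C\C((t))$. By the Riemann--Roch theorem, this is a
system of $dm\delta+O(1)$ forms of degree $d$ in $nm\delta+O(1)$ variables over
$\C((t))$. For large $m$, Lemma~\ref{lem:prime3} gives a non-trivial solution
over $\C((t^{1/e}))$ with $e$ prime to $3$. The assertion follows since
$E\otimes_\C\C((t^{1/e}))\to E((t^{1/e}))$ is injective.
\end{proof}

\subsection{Passage to the field $k$}

\begin{prop}\label{prop:three}
A form $f$ of degree $d$ in $n>d\,d_3$ variables over $k((t))$ is isotropic over
some allowed extension.
\end{prop}
\begin{proof}
Suppose not. After scaling, $f$ has coefficients in $k[[t]]$. By
Lemma~\ref{lem:depth}, we may truncate the coefficients, so that $f$ is defined
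over $\Lambda[t]$ for a finitely generated $\Qbar$-subalgebra
$\Lambda\subset k$ of positive dimension. Let
$X\subset\PP^{n-1}\times\A^1_\Lambda$ be the hypersurface $f=0$.

Partition the fiber of $X$ over $\Frac(\Lambda[t])$ into smooth integral locally
closed subsets $S_j$. Apply resolution of singularities to their closures over
$\Frac(\Lambda)[t]$, and spread out. After inverting an element of $\Lambda$, we
obtain a monic polynomial $q\in\Lambda[t]$ and finitely many projective
morphisms $X_j\to X$ with the following properties.
\begin{enumerate}
\item[(1)] The scheme $X_j$ is smooth over $\Lambda$. The divisor of $t$ on
$X_j$ is $\sum_im_{ij}D_{ij}$, where the $D_{ij}$ are smooth over $\Lambda$ and
have normal crossings relative to $\Lambda$.
\item[(2)] Every field-valued point of $X$ at which $q\ne0$ lifts to some $X_j$.
\end{enumerate}
For (2), we take the resolutions to be isomorphisms over the $S_j$. Let $Z$ be
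the disjoint union of the $D_{ij}$ with $3\nmid m_{ij}$. It is smooth and
projective over $\Lambda$.

Put $B:=\Spec(\Lambda\otimes_{\Qbar}\C)$. Consider a morphism from a smooth
irreducible complex curve $\Gamma$ to $B$, and put $E:=\C(\Gamma)$. By
Lemma~\ref{lem:curve}, $X$ has an $E((s))$-point with $t=s^e$ and $3\nmid e$.
Since $q$ is monic, this point lifts to some $X_j$ by (2). By properness over
$\A^1_\Lambda$, it extends to an $E[[s]]$-point. If $b_i$ is its order of
contact with $D_{ij}$, then $e=\sum_im_{ij}b_i$. Hence $b_i>0$ for some $i$ with
$3\nmid m_{ij}$, and so $Z(E)\ne\emptyset$.

By Theorem~\ref{thm:GHMS}, $Z_{\C(B)}$ contains a rationally connected
subvariety $W$. The field $k':=\Frac(k\otimes_{\Qbar}\C)$ contains $\C(B)$, and
$Z$ has a point over $k'':=k'(W)$. Let $Z^\circ\subset Z_k$ be the dense open
subset obtained by removing from each $D_{ij}$ its intersections with the other
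components of the divisor of $t$. Since $Z_k$ is smooth, $Z^\circ$ has a point
over $k''((\varepsilon))$. This field is admissible by Lemma~\ref{lem:adm}.
Hence $Z^\circ(k)\ne\emptyset$ by $(*)$.

At such a $k$-point, the completed local ring of $(X_j)_k$ is
$k[[s,s_2,\dots,s_l]]$, and $t$ is a unit times $s^m$ with $3\nmid m$. Setting
$s_2=\dots=s_l=0$, we get a point of $X$ over the field $k((s))$, which is
totally ramified of degree $m$ over $k((t))$. This is a contradiction.
\end{proof}

\section{Forms in more than $d\,d_2$ variables}\label{sec:two}

\subsection{The Hasse invariant of a cyclic quotient}

\begin{notation}\label{not:quotient}
Let $N\ge2$ be a power of $2$, and let $u$ be a point of $\cG$ of exact order
$N$ over $\overline{\Q}_2$. The series $[N](x)/[N/2](x)$ has constant term $2$
and reduction $x^{3N^2/4}$. Hence $u$ is a root of an Eisenstein polynomial,
$\Z_2[u]$ is a discrete valuation ring, and
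\[
R:=\Z_2[u]/(2)=\F_2[u]/(u^{3N^2/4}).
\]
Put
\[
g(h):=\prod_{0\le j<N}\bigl(h+_{\cG}[j](u)\bigr).
\]
By Lubin's theorem on quotients by finite subgroups
(\cite[Theorem~1.4]{Lub}), there is a formal group law $\cG'$ over $\Z_2[u]$
such that $g$ is a homomorphism $\cG\to\cG'$. In the following, we reduce $\cG$,
$\cG'$ and $g$ to $R$. We write $[j]'$ for multiplication by $j$ on $\cG'$, and
define $\theta\in R$ by
\[
[2]'(x)=\theta x^2+(\text{higher terms}).
\]
\end{notation}

\begin{lem}\label{lem:hasse}
We have $\theta^m\ne0$ for $0\le m<3N/2$.
\end{lem}
\begin{proof}
The series $g$ is a unit times the distinguished polynomial
$G(h):=\prod_{0\le j<N}(h-[j](u))$, and
\begin{equation}\label{eq:isogeny}
g(h^4)=[2]'(g(h))\quad\text{in }R[[h]].
\end{equation}
Modulo $u$, we have $g(h)=h^N$, hence $[2]'(x)=x^4$. In particular,
$\theta\in(u)$.

In characteristic $2$, a homomorphism of formal group laws with vanishing linear
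term has the form $\psi(x^2)$, where $\psi$ is a homomorphism from the Frobenius
twist. Applying this twice, we see that $[2]'(x)$ is a series in $x^4$ over
$R/(\theta)$. By the previous paragraph, it is a unit times $x^4$. So
(\ref{eq:isogeny}) and the uniqueness in the Weierstrass preparation theorem
give $G(h^4)=G(h)^4$ over $R/(\theta)$. Every non-leading coefficient $\gamma$
of $G$ thus satisfies $\gamma\equiv\gamma^4\pmod\theta$. Since $\gamma$ is
nilpotent, $\gamma\in(\theta)$.

Now $[j](u)\equiv u\pmod{u^2}$ for odd $j$, and $[j](u)\equiv0\pmod{u^2}$ for
even $j$. So the coefficient of $h^{N/2}$ in $G$ is a unit times $u^{N/2}$.
Therefore $\theta^m$ divides $u^{mN/2}$, which is non-zero for $m<3N/2$.
\end{proof}

\begin{lem}\label{lem:nonzero}
Let $d,\rho,\nu$ be positive integers with $\rho d_2<\nu\le N$. Then
$g([d](h))^\rho$ is non-zero in $R[[h]]/(g(h)^\nu)$.
\end{lem}
\begin{proof}
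By Weierstrass division, $R[[h]]$ is free of rank $N$ over $R[[x]]$ via
$x\mapsto g(h)$. Since $g([d](h))=[d]'(g(h))$, it suffices to show that
$[d]'(x)^\rho\notin(x^\nu)$. Multiplication by an odd integer has linear term
$x$, so
\[
[d]'(x)=\theta^{d_2-1}x^{d_2}+(\text{higher terms}).
\]
Hence the coefficient of $x^{\rho d_2}$ in $[d]'(x)^\rho$ is
$\theta^{\rho(d_2-1)}$. It is non-zero by Lemma~\ref{lem:hasse}.
\end{proof}

\subsection{An equivariant form of Lang's count}

\begin{prop}\label{prop:two}
A form $f$ of degree $d$ in $n>d\,d_2$ variables over $k((t))$ is isotropic over
some allowed extension.
\end{prop}
\begin{proof}
Suppose not. After scaling, write $f=\sum_{i\ge0}t^if^{(i)}$ with forms
$f^{(i)}$ over $k$, and let $c$ be as in Lemma~\ref{lem:depth}. Choose
$b\in\Z_{>0}$ so large that
\[
\rho:=db+c\quad\text{and}\quad\nu:=nb\quad\text{satisfy}\quad\rho d_2<\nu.
\]
Fix a power of two $N\ge\nu$. For vectors of unknowns $x_0,\dots,x_{bN-1}$, each
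of length $n$, and one more unknown $w$, we expand
\begin{equation}\label{eq:expand}
\sum_{i\ge0}(ws^N)^if^{(i)}\Bigl(\sum_{0\le j<bN}x_js^j\Bigr)
=\sum_{j\ge0}\Phi_j(x,w)s^j.
\end{equation}
Each $\Phi_j$ is a polynomial over $k$, homogeneous of degree $d$ in $x$. If
$x_j$ has weight $j$ and $w$ has weight $N$, then $\Phi_j$ has weight $j$.

We first claim that the system
\begin{equation}\label{eq:system}
\Phi_j(x,w)=0\qquad(0\le j<\rho N)
\end{equation}
has no solution over $k$ with $x\ne0$ and $w\ne0$. Given such a solution, make
$L:=k((s))$ an allowed extension of $k((t))$ by $t=ws^N$. Write
$\sum_jx_js^j=s^m\xi$ with $\xi$ primitive and $m<bN$. By (\ref{eq:expand}),
$f(\xi)$ has $s$-adic order at least $\rho N-dm>cN$. This contradicts the choice
of $c$.

Next, we view (\ref{eq:system}) as a section of a vector bundle. Let $\cL$ be
the line bundle $\oo(1)$ on $\PP^{N^2}_k$, and use the same letter for its
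pull-backs. Let $\mathbf{P}\to\PP^{N^2}_k$ be the projective bundle of lines in
\[
\bigoplus_{0\le j<bN}(\cL^{\otimes j})^{\oplus n},
\]
and let $\mathcal{H}$ be the dual of its tautological line bundle. Let
$Q^\circ\to\mathbf{P}$ be the complement of the zero section in the total space
of $\cL^{\otimes N}$. It is open in a $\PP^1$-bundle $Q$ over $\mathbf{P}$. On
$Q^\circ$ we have tautological sections $x_j$ of
$(\mathcal{H}\otimes\cL^{\otimes j})^{\oplus n}$ without common zeros, and a
nowhere vanishing section $w$ of $\cL^{\otimes N}$. Hence
$(\Phi_j(x,w))_{j<\rho N}$ is a section of
\[
\mathcal{E}:=\bigoplus_{0\le j<\rho N}\mathcal{H}^{\otimes d}\otimes\cL^{\otimes j}.
\]
By the claim, it vanishes at no $k$-point. By Proposition~\ref{prop:euler}, we
reach a contradiction once we show that the top Chern class of $\mathcal{E}$ in
$A(Q^\circ)$ is non-zero.

Put $u:=c_1(\cL)$ and $h:=c_1(\mathcal{H})$. Since the $x_j$ have no common
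zero, the series
\[
\Pi:=\prod_{0\le j<bN}\bigl(h+_{\cG}[j](u)\bigr)^n
\]
vanishes in $A(\mathbf{P})$. The resulting surjection
$\F_2[[u,h]]/(u^{N^2+1},\Pi)\to A(\mathbf{P})$ is an isomorphism. Indeed, both
sides are free of rank $nbN$ over $\F_2[u]/(u^{N^2+1})$, by Weierstrass division
and the projective bundle formula respectively. Homotopy invariance and
localization along the zero section of $\cL^{\otimes N}$ now give
\[
A(Q^\circ)=\F_2[[u,h]]/(u^{N^2+1},\Pi,[N](u)).
\]
In the ring $R$ of Notation~\ref{not:quotient}, we have $u^{N^2+1}=0$ and
$[N](u)=0$. So $[j](u)\in R$ depends only on $j$ modulo $N$, and $\Pi$ maps to
$g(h)^\nu$ in $R[[h]]$. We obtain a ring homomorphism
\[
A(Q^\circ)\to R[[h]]/(g(h)^\nu).
\]
It sends the top Chern class
$\prod_{0\le j<\rho N}([d](h)+_{\cG}[j](u))$ of $\mathcal{E}$ to
$g([d](h))^\rho$, which is non-zero by Lemma~\ref{lem:nonzero}.
\end{proof}

\section{A field of non-integral Diophantine dimension}\label{sec:main}

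\subsection{Main Theorem}

\begin{construction}\label{const:K}
Let $F_0$ be the Henselization of $k(t)$ at $t=0$, and fix an algebraic closure
$\overline{F}_0$. It is countable. Choose a sequence $(\phi_j)_{j\ge0}$ in which
every form over $\overline{F}_0$ of any degree $d$ in more than
$d\cdot\min(d_2,d_3)$ variables occurs infinitely often, and no other form
occurs. We define a tower of allowed extensions
$F_0\subset F_1\subset\cdots$ in $\overline{F}_0$.

If $\phi_j$ is not defined over $F_j$, put $F_{j+1}:=F_j$. Otherwise, note that
the completion of $F_j$ is $k((t_j))$ for a uniformizer $t_j\in F_j$. By
Proposition~\ref{prop:three} or Proposition~\ref{prop:two}, $\phi_j$ is
isotropic over an allowed extension $L$ of $k((t_j))$. Since the residue
characteristic is $0$, $L$ is generated by $(at_j)^{1/e}$ for some
$a\in k^\times$, where $e$ is its degree. Put $F_{j+1}:=F_j((at_j)^{1/e})$. This
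Henselian field has completion $L$, so $\phi_j$ is isotropic over $F_{j+1}$ by
Greenberg's theorem (\cite{Gre}).

Finally, put $K:=\bigcup_jF_j$. It is a countable Henselian valued field with
residue field $k$. If its valuation $v$ is normalized by $v(t)=1$, then
$v(K^\times)\subset\Z_{(3)}$.
\end{construction}

\begin{thm}[Main Theorem]\label{thm:main}
Every form of degree $d$ in more than $d\cdot\min(d_2,d_3)$ variables over $K$
is isotropic. The sextic form in nine variables
\[
f_0(X_0)+tf_0(X_1)+t^2f_0(X_2),
\]
where $f_0$ is as in Lemma~\ref{lem:sextic} and each $X_i$ is a triple of
variables, is anisotropic over $K$. Consequently, $K$ is $C_{3/2}$ but not
$C_1$, and
\[
\log_69\le\dd(K)\le3/2.
\]
\end{thm}
\begin{proof}
A form over $K$ is defined over $F_j$ for all large $j$, so the first assertion
holds by construction. Since $d_2d_3\le d$, we have $\min(d_2,d_3)\le d^{1/2}$.
Hence $K$ is $C_{3/2}$.

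Since $f_0$ is anisotropic over the residue field, for any non-zero $X\in K^3$
the valuation $v(f_0(X))$ is six times the least valuation of a coordinate of
$X$. Thus $v(t^if_0(X_i))\in i+3\Z_{(3)}$ whenever $X_i\ne0$. The non-zero terms
of the sum have distinct valuations, so the sum vanishes only if
$X_0=X_1=X_2=0$. In particular, if $K$ is $C_r$, then $9\le6^r$.
\end{proof}

\subsection{Higher dimensions}

\begin{cor}\label{cor:higher}
For $m\in\Z_{\ge1}$, the field $K_m:=K((t_2))\cdots((t_m))$, with $K_1:=K$,
satisfies
\[
m<m-1+\log_69\le\dd(K_m)\le m+\tfrac12.
\]
\end{cor}
\begin{proof}
If a sextic $f$ is anisotropic over a field $E$, then
$\sum_{0\le i<6}\tau^if(X_i)$ is anisotropic over $E((\tau))$. This gives the
lower bound.

For the upper bound, it suffices to check that the theorems of Lang--Nagata and
Greenberg hold for real exponents. Let $E$ be a $C_r$ field which is not
algebraically closed. Suppose that $\rho$ forms of degree $d$ in $\nu>\rho d^r$
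variables over $E$ have no non-trivial common zero, and fix $\lambda$ with
$d^r<\lambda<\nu/\rho$. By iterating a norm form, we find an anisotropic form in
an arbitrarily large number $M$ of variables. Substitute
$\lfloor M/\rho\rfloor$ independent copies of the system into it, and set the
remaining variables to zero. The new form is anisotropic, its degree is
multiplied by $d$, and it has $\nu\lfloor M/\rho\rfloor\ge\lambda M$ variables
if $M$ is large. Repeating this step contradicts the property $C_r$.

Now let $f$ be a form of degree $d$ in $n>d^{r+1}$ variables over $E[[\tau]]$,
and let $c\in\Z_{>0}$. For a vector $x$ of polynomials of degree less than $b$,
the congruence $f(x)\equiv0\pmod{\tau^{db+c}}$ is a system of $db+c$ forms in
$nb$ variables. For large $b$ it has a non-trivial solution, by the previous
paragraph. Dividing by a power of $\tau$, we get a primitive zero of $f$ modulo
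$\tau^c$. Since $c$ is arbitrary, $f$ is isotropic by \cite{Gre}. Hence
$E((\tau))$ is $C_{r+1}$.
\end{proof}

\begin{thebibliography}{GHMS05}
\bibitem[AK81]{AK}
G.~I.~Arkhipov, A.~A.~Karatsuba, On local representation of zero by a form,
Izv. Akad. Nauk SSSR Ser. Mat. 45 (1981), 948--961.
\bibitem[Ax65]{Ax}
J.~Ax, A field of cohomological dimension $1$ which is not $C_1$,
Bull. Amer. Math. Soc. 71 (1965), 717.
\bibitem[CTM04]{CTM}
J.-L.~Colliot-Th\'el\`ene, D.~Madore, Surfaces de Del Pezzo sans point rationnel
sur un corps de dimension cohomologique un, J. Inst. Math. Jussieu 3 (2004),
1--16.
\bibitem[ELW15]{ELW}
H.~Esnault, M.~Levine, O.~Wittenberg, Index of varieties over Henselian fields
and Euler characteristics of coherent sheaves, J. Algebraic Geom. 24 (2015),
693--718.
\bibitem[GK26]{GK}
F.~Gambardella, K.~Kartas, Transfer principles and the Kato--Kuzumaki
conjecture, arXiv:2603.01815.
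\bibitem[GHMS05]{GHMS}
T.~Graber, J.~Harris, B.~Mazur, J.~Starr, Rational connectivity and sections of
families over curves, Ann. Sci. \'Ecole Norm. Sup. (4) 38 (2005), 671--692.
\bibitem[Gre66]{Gre}
M.~J.~Greenberg, Rational points in Henselian discrete valuation rings,
Publ. Math. IH\'ES 31 (1966), 59--64.
\bibitem[Haz78]{Haz}
M.~Hazewinkel, Formal groups and applications, Academic Press, 1978.
\bibitem[Lan52]{Lang}
S.~Lang, On quasi algebraic closure, Ann. of Math. (2) 55 (1952), 373--390.
\bibitem[LM07]{LM}
M.~Levine, F.~Morel, Algebraic cobordism, Springer Monographs in Mathematics,
Springer, 2007.
\bibitem[Lub67]{Lub}
J.~Lubin, Finite subgroups and isogenies of one-parameter formal Lie groups,
Ann. of Math. (2) 85 (1967), 296--302.
\bibitem[Mer91]{Mer}
A.~S.~Merkurjev, Simple algebras and quadratic forms,
Izv. Akad. Nauk SSSR Ser. Mat. 55 (1991), 218--224.
\bibitem[Nag57]{Nag}
M.~Nagata, Note on a paper of Lang concerning quasi algebraic closure,
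Mem. Coll. Sci. Univ. Kyoto Ser. A Math. 30 (1957), 237--241.
\bibitem[Poo17]{Poo}
B.~Poonen, Rational points on varieties, Graduate Studies in Mathematics 186,
Amer. Math. Soc., 2017.
\end{thebibliography}

\end{document}
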